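\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\dist}{\mathrm{dist}}

\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\numberwithin{equation}{section}

\title{Trend to Equilibrium and Eternal Solutions \\ under Finite Energy for Maxwell and Soft Collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
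\maketitle

\begin{abstract}
We study the space homogeneous Boltzmann and Landau equations in $\R^3$ for exponents $-4<\gamma\le 0$, the Coulomb case included, with no moment assumption beyond finite energy. Every H-solution converges in quadratic Wasserstein distance to the Maxwellian with the same energy, whatever the angular kernel. For the Landau equation and for non-cutoff kernels, solutions with non-increasing entropy also converge in relative entropy, at an algebraic rate as soon as one moment of order $>2$ is finite. For the same singular kernels, and for Maxwell molecules with any kernel, we prove Villani's conjecture that eternal solutions with finite energy are Maxwellian. The proofs apply Rousset's parallel coupling and parallelogram inequality to a single collision, which bounds the distance to equilibrium in terms of the entropy production and the energy tail. A dispersion argument then shows that energy can neither leave to infinite velocity nor arrive from there. Two counter-examples show that the quantitative statements must depend on the tail.
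\end{abstract}

\tableofcontents

\section{Summary and contents}
\subsection{Summary}
Consider the space homogeneous Boltzmann or Landau equation in $\R^3$, with a collision rate proportional to $|v-v_*|^\gamma$ and $-4<\gamma\le0$. This range contains Maxwell molecules ($\gamma=0$), the soft inverse power laws, and the Coulomb interaction ($\gamma=-3$). Every finite-energy velocity distribution other than a Dirac mass can be \emph{normalized} so that
\begin{equation}\label{eq:norm}
\int f=1,\qquad \int v\,f=0,\qquad \int |v|^2f=1 .
\end{equation}
We denote by $M$ the normalized Maxwellian and by $D(f)$ the entropy production, and we set
\[
W(f)=W_2(f,M),\qquad h(f)=\int f\ln\frac fM,\qquad T(f,R)=\int_{|v|>R}|v|^2f .
\]

The conservation laws and the H-theorem control the mass, the energy, the entropy and the time integral of $D$. Two classical questions ask whether these bounds are enough.
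\begin{enumerate}[(A)]
\item Does every solution converge to $M$ as $t\to+\infty$?
\item Is $M$ the only solution defined for all negative times? This is Villani's conjecture on eternal solutions \cite{Vil02}.
\end{enumerate}
Both questions meet the same obstacle. When $\gamma\le0$ no moment is produced, and part of the energy might leave to infinite velocity as $t\to+\infty$, or arrive from there as $t\to-\infty$. The solution would then approach a Maxwellian colder than $M$, or even a Dirac mass. We answer (A) positively for all kernels. We answer (B) positively for the Landau equation, for non-cutoff kernels, and for Maxwell molecules.

Our starting point is an idea of Rousset \cite{Rou13,Rou14}. Let $(u,v)$ be a coupling of $M$ and $f$, and let $(u_*,v_*)$ be an independent copy. If the collisions of $(u,u_*)$ and $(v,v_*)$ are coupled by a rotation of the sphere of directions, the mean square distance drops by a multiple of
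\begin{equation}\label{eq:C}
\cC=\E\big[\,|u-u_*||v-v_*|-(u-u_*)\cdot(v-v_*)\big].
\end{equation}
Rousset bounds $\cC$ from below by means of the parallelogram inequality
\begin{equation}\label{eq:par}
\E\big|(X-X_*)\times(U-U_*)\big|^2\ \ge\ 2\min_{\ell\text{ line}}\E\,\dist(X,\ell)^2\ \min_{\lambda\in\R,\,a\in\R^3}\E|U-\lambda X-a|^2 .
\end{equation}
He runs the coupling along the dynamics, which is possible only for Maxwell molecules. We use it for one fictitious collision at a fixed time. By the triangle inequality, such a collision cannot bring $f\otimes f$ much closer to equilibrium unless it moves $f\otimes f$, and the entropy production of any kernel bounds this displacement. We obtain, for $R'\ge R\ge2$,
\begin{equation}\label{eq:main}
W(f)^2\le C\Big(T(f,R)+R^{-1}+R^4\,T(f,R')+R^4R'^4D(f)^{1/2}\Big).
\end{equation}
The same parallelogram computation, with $U$ a logarithmic gradient, bounds $h(f)$ by $\ln D(f)$ for the Landau equation. This is what controls the entropy in the remote past.

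It remains to control $T$ uniformly in time. To leading order, a fast particle meets particles at rest, and its energy undergoes a linear fragmentation. The time needed by a unit of energy to reach low velocities is random, and its law spreads out when the starting speed grows. Energy coming from infinity therefore cannot arrive during any given bounded time interval. A quantitative form of this observation bounds the tail in both directions of time.

The method has the following scope.
\begin{description}
\item[Moments] Only the energy is assumed finite.
\item[Regularity] No smoothness and no pointwise lower bound are assumed.
\item[Kernels] Inequality \eqref{eq:main} and the tail bounds hold with or without cutoff.
\item[Rates] The exponents can be computed from the proofs. They are small and not optimal.
\item[Cases left open] For $\gamma<0$ with angular cutoff we do not prove (B), and in (A) we do not obtain convergence in entropy. Hard potentials are not considered.
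\end{description}

Two counter-examples complete the picture for $\gamma<0$.
\begin{enumerate}[(i)]
\item Bounds on the initial energy and entropy give no rate of convergence.
\item The tail terms cannot be removed from \eqref{eq:main}.
\end{enumerate}

\subsection{Contents}
Section~\ref{sec:context} reviews earlier work. Section~\ref{sec:sol} defines the equations and their solutions. The results are stated in Section~\ref{sec:results} and the counter-examples in Section~\ref{sec:cex}.

Section~\ref{sec:facts} collects standard facts. Section~\ref{sec:tail} proves the tail bounds and deduces the two theorems. Section~\ref{sec:ineq} proves the parallelogram inequality and the two functional inequalities.

\section{Context and results}
\subsection{Context}\label{sec:context}
We refer to \cite{Vil02} for a general account, and mention only the closest works.
\begin{description}
\item[Weak solutions] Villani \cite{Vil98} constructed H-solutions for soft potentials from any datum with finite energy and entropy. Smooth solutions are now available for suitable data \cite{GS,ISV}. We do not use this regularity theory.
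\item[Trend to equilibrium (i)] For Maxwell molecules, convergence under finite energy is classical \cite{Tan}, and it can be arbitrarily slow \cite{CL}.
\item[Trend to equilibrium (ii)] For soft potentials, the convergence theorems known to us assume higher moments. Toscani and Villani \cite{TV00} treat mollified kernels and rapidly decaying data. Carlen, Carvalho and Lu \cite{CCL} prove time-averaged $L^1$ convergence of weak solutions of the Boltzmann equation under a moment of order greater than $2+|\gamma|$. They also obtain algebraic rates for cutoff kernels with $-1\le\gamma<0$, and lower bounds in terms of the initial tail. For the Landau--Coulomb equation, Carrapatoso, Desvillettes and He \cite{CDH} prove algebraic decay of the entropy under a moment of order greater than $19/2$.
\item[Eternal solutions] The conjecture is known for the Landau equation with Maxwell molecules. It is also known for the Boltzmann equation with Maxwell molecules when all moments are finite, by work of Bobylev and Cercignani; see \cite{Vil02} for both results. It fails for infinite energy \cite{BC}. Lu and Mouhot \cite{LM} proved it for hard potentials with cutoff, where moments are produced. We know of no earlier proof for Maxwell molecules under finite energy alone, or for any soft potential.
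\item[Coupling] The decay of $W$ for Maxwell molecules is due to Tanaka \cite{Tan}. The coupling formula and inequality \eqref{eq:par} are due to Rousset \cite{Rou13,Rou14}, who deduced power law rates from moments of order $>2$. We reprove both in the form needed here.
\item[Entropy production] Sobolev bounds in terms of $D$ go back to \cite{ADVW,DV,Des}, with constants that depend on the entropy or on directional temperatures. We need constants free of both. Our argument borrows the computation of \cite{DV} for Maxwell molecules, the use of Gaussian weights from \cite{Des}, and the weakened coercivity used for measure data in \cite{MY}.
\item[Fragmentation] The linear model of Section~\ref{sec:tail} is the tagged fragment of a self-similar fragmentation \cite{Ber}. Its absorption time is an exponential functional of a subordinator \cite{BY}. For $\gamma=0$, our dispersion argument is a quantitative version of the Choquet--Deny argument.
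\end{description}

\subsection{Collision spheres and solutions}\label{sec:sol}
For a pair $(v,v_*)$ we write
\[
z=v-v_*,\qquad n=z/|z|,\qquad F=f(v)f(v_*),\qquad \Phi=\phi(v)+\phi(v_*).
\]
A \emph{collision sphere} is obtained by fixing $v+v_*$ and $|z|$ and letting $n$ vary in $\S^2$. The quantity $|v|^2+|v_*|^2$ is constant on it. A bar denotes the average over the collision sphere, and $\nabla_S$ the gradient in $n$. Collisions act on $n$ through one of two generators.
\begin{description}
\item[Boltzmann] $Lw=\int (K_\theta w-w)\,\beta(\d\theta)$, where $K_\theta w(n)$ is the mean of $w$ on the circle at angle $\theta$ from $n$. Here $\beta$ is a measure on $(0,\pi/2]$ with $0<\int\theta^2\beta(\d\theta)<\infty$. The restriction to $\theta\le\pi/2$ is harmless, since $F$ and $\Phi$ are even in $n$.
\item[Landau] $L$ is the Laplacian of $\S^2$.
\end{description}
We call the kernel \emph{singular} in the Landau case. We also call it singular in the Boltzmann case when $\beta(\d\theta)\ge c\,\theta^{-1-\nu}\d\theta$ on some interval $(0,\theta_0]$, with $0<\nu<2$. The kernels of inverse power laws are singular.

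Let $\cE(w_1,w_2)=-\overline{w_1Lw_2}$ be the Dirichlet form, extended in the usual symmetric way. It is a function of $(v,v_*)$ which is constant on each collision sphere. Double integrals are taken with respect to $\d v\,\d v_*$. The entropy production is
\[
D(f)=\frac12\iint|z|^\gamma\,\cE(F,\ln F)\in[0,\infty],
\]
where $\cE(F,\ln F)$ stands for $4\,\overline{|\nabla_S\sqrt F|^2}$ in the Landau case.

\begin{Def}\label{def:sol}
A \emph{solution} on an interval is a weakly continuous family of normalized densities $f_t$ with finite entropy, such that $D(f_t)$ is locally integrable and
\begin{equation}\label{eq:weak}
\frac{\d}{\d t}\int\phi f_t=-\frac12\iint|z|^\gamma\,\cE(F_t,\Phi),\qquad \phi\in C_c^\infty(\R^3),
\end{equation}
in the time-integrated sense. When $\gamma=0$, a \emph{measure solution} is a weakly continuous family of normalized probability measures satisfying \eqref{eq:weak} with right-hand side $\frac12\iint L\Phi\,\d F_t$. No entropy condition is imposed on measure solutions.
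\end{Def}
Up to the unit of time, these are the H-solutions of \cite{Vil98}. Those constructed there satisfy $\int_0^\infty D(f_t)\,\d t\le h(f_0)$. For $s\le t$ we set
\[
J(s,t)=\int_s^tD(f_\tau)\,\d\tau\quad\text{if }\gamma<-2,\qquad J(s,t)=0\quad\text{if }\gamma\ge-2 .
\]
Unless stated otherwise, the positive constants $c$ and $C$ depend only on $\gamma$ and $L$.

\subsection{Results}\label{sec:results}
We begin with two functional inequalities.

\begin{Pro}\label{pro:dist}
For every kernel, inequality \eqref{eq:main} holds for all normalized densities $f$ and all $R'\ge R\ge2$.
\end{Pro}

\begin{Pro}\label{pro:ent}
Assume that the kernel is singular. Let $f$ be a normalized density with finite entropy, and let $R\ge3$ satisfy $T(f,R)\le1/2$. Then
\begin{equation}\label{eq:ent}
h(f)\le C\ln\big(R\,(2+D(f))\big).
\end{equation}
If in addition $D(f)\le1$, then $h(f)\le C_R\,W(f)^{a}$, where $a>0$ depends only on the kernel.
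\end{Pro}

The next statement controls the energy at large velocities. Set $\kappa=\min(1,4+\gamma)$ and $\delta=\kappa/60$.

\begin{Pro}\label{pro:tail}
Let $f$ be a solution or a measure solution, for any kernel, and let $R\ge1$.
\begin{enumerate}[(i)]
\item If $f$ is defined on $[0,\infty)$, then for all $t\ge0$,
\[
T(f_t,R)\le C\int|v|^2\min\Big(1,\frac{|v|}R\Big)f_0+CR^{-\delta}\big(1+J(0,t)^{1/2}\big).
\]
\item If $f$ is defined on $(-\infty,0]$, then for all $t\le0$,
\[
T(f_t,R)\le CR^{-\delta}\Big(1+\sup_{\rho\ge1}\rho^{-\delta}J(t-\rho^5,t)^{1/2}\Big).
\]
\end{enumerate}
\end{Pro}

The two main results follow from these propositions.

\begin{The}[Trend to equilibrium]\label{the:A}
Let $-4<\gamma\le0$, and let $f$ be a solution on $[0,\infty)$ with $\int_0^\infty D(f_t)\,\d t<\infty$.
\begin{enumerate}[(i)]
\item For every kernel, $W_2(f_t,M)\to0$ as $t\to\infty$.
\item Assume that the kernel is singular, and that $h(f_t)\le h(f_s)$ for almost every $s$ and all $t\ge s$. Then $h(f_t)\to0$. If moreover $\int|v|^{2+\eps}f_0<\infty$ for some $\eps>0$, then $h(f_t)=O(t^{-a'})$, where $a'>0$ depends only on $\eps$, $\gamma$ and $L$.
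\end{enumerate}
\end{The}

\begin{The}[Eternal solutions]\label{the:B}
In each of the following cases, $f_t=M$ for all $t\le0$.
\begin{enumerate}[(i)]
\item $f$ is a measure solution on $(-\infty,0]$ of the Boltzmann equation with $\gamma=0$ and arbitrary $\beta$.
\item The kernel is singular, $-4<\gamma\le0$, and $f$ is a solution on $(-\infty,0]$ satisfying the H-theorem
\begin{equation}\label{eq:H}
h(f_t)+\int_s^tD(f_\tau)\,\d\tau\le h(f_s),\qquad s\le t\le0 .
\end{equation}
\end{enumerate}
\end{The}
In (ii), the entropy is not assumed to stay bounded as $t\to-\infty$.

\subsection{Two counter-examples}\label{sec:cex}
Let $\gamma<0$. Let $f_0^m$ be the normalized mixture of a centered Maxwellian and of the uniform law on $\{m<|v|<2m\}$, each carrying half of the energy. By convexity, $h(f_0^m)\le C$ for large $m$. Let $f^m$ be a solution with this initial datum and with $\int_0^\infty D(f^m_t)\,\d t\le C$. The first lemma is a variant of the lower bounds of \cite{CCL}.

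\begin{Lem}[No rate from energy and entropy alone]\label{lem:cex}
For every $t>0$,
\[
\liminf_{m\to\infty}\ \inf_{0\le s\le t}W(f_s^m)^2\ge\frac12 .
\]
\end{Lem}
\begin{proof}
Estimate \eqref{eq:drift} below gives $T(f_s^m,m/2)\ge\frac12-o(1)$, uniformly for $s\le t$. In any coupling $(u,v)$ of $M$ and $f^m_s$, the event $\{|v|>m/2\}$ has probability at most $4/m^2$. The $L^2$ norm of $u$ on this event therefore tends to zero, while that of $v$ is at least $2^{-1/2}-o(1)$.
\end{proof}

\begin{Lem}[The tail terms are necessary]
There are normalized densities $g_k$ with $D(g_k)\to0$ and $W(g_k)^2\ge1/3$.
\end{Lem}
\begin{proof}
Apply Lemma~\ref{lem:cex} with $t=k$, take $m$ large, and choose $s\le k$ such that $D(f_s^m)\le C/k$.
\end{proof}

\section{Standard notation and facts}\label{sec:facts}
\subsection{The angular generator}
Taylor's formula gives $|Lw|\le C\|\nabla_S^2w\|_\infty$.

In the Boltzmann case, $-L$ has eigenvalue $\int(1-P_l(\cos\theta))\beta(\d\theta)$ on spherical harmonics of degree $l$. For each $\theta\in(0,\pi/2]$ we have $\sup_{l\ge1}P_l(\cos\theta)<1$. Hence $L$ has a spectral gap, as does the Laplacian. Together with $(x-y)\ln(x/y)\ge4(\sqrt x-\sqrt y)^2$, this gives
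\begin{equation}\label{eq:poin}
\overline{\big(\sqrt F-\sqrt{\overline F}\,\big)^2}\le2\Big(\overline F-\overline{\sqrt F}^{\,2}\Big)\le C\,\cE(\sqrt F,\sqrt F)\le C\,\cE(F,\ln F).
\end{equation}
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|\cE(F,\Phi)|\le C\,\cE(F,\ln F)^{1/2}\ \overline F^{\,1/2}\ \|\nabla_S\Phi\|_\infty ,
\end{equation}
where the supremum is taken on the collision sphere. On every sphere where $\cE(F,\ln F)$ and $\overline F$ are finite, we also have $\cE(F,\Phi)=-\overline{F\,L\Phi}$.

\subsection{Test functions}
\begin{Lem}\label{lem:sphere}
Let $N_k$ be the supremum of $|\nabla^k\phi|$ on the centered ball of radius $2\max(|v|,|v_*|)$. For $z\ne0$,
\begin{gather*}
\|\nabla_S\Phi\|_\infty\le C\min(|z|N_1,|z|^2N_2),\qquad |L\Phi|\le C|z|^2N_2,\\
|\nabla_{v_*}L\Phi|\le C(|z|N_2+|z|^2N_3).
\end{gather*}
\end{Lem}
\begin{proof}
Write $\Phi=\phi(y+z/2)+\phi(y-z/2)$, where $y$ is the midpoint of the pair. On the collision sphere,
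\[
|\nabla_z\Phi|\le C\min(N_1,|z|N_2),\qquad |\nabla_z^2\Phi|\le CN_2,\qquad |\nabla_z^3\Phi|\le CN_3 .
\]
This gives the first two bounds.

The operator $L$ commutes with $\nabla_y$. The second bound applied to $\nabla\phi$ thus gives $|\nabla_yL\Phi|\le C|z|^2N_3$. It also commutes with the generators $X$ of rotations and dilations of $z$. Hence
\[
|z||\nabla_zL\Phi|\le C\max_X|LX\Phi|\le C(|z|^2N_2+|z|^3N_3).\qedhere
\]
\end{proof}
Set $\cN=\{|z|<1\}$ if $\gamma<-2$, and $\cN=\emptyset$ otherwise. This set is a union of collision spheres, so \eqref{eq:weak} reads
\begin{equation}\label{eq:split}
\frac{\d}{\d t}\int\phi f_t=\frac12\iint_{\cN^c}|z|^\gamma F_t\,L\Phi-\frac12\iint_{\cN}|z|^\gamma\cE(F_t,\Phi).
\end{equation}
By \eqref{eq:CS} and Lemma~\ref{lem:sphere}, the right-hand side is at most $C\|\nabla^2\phi\|_\infty(1+\one_{\gamma<-2}D(f_t)^{1/2})$. Truncation and dominated convergence extend \eqref{eq:split} to all $\phi\in C^2$ with bounded Hessian. The product rule then applies to test functions that are $C^1$ in time with values in this space.

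Using \eqref{eq:CS} on all spheres, and the fact that $|z|^\gamma\min(|z|^2,|z|^4)\le1+|z|^2$, we also get
\begin{equation}\label{eq:cont}
\Big|\int\phi\,(f_t-f_s)\Big|\le C_\phi\int_s^tD(f_\tau)^{1/2}\d\tau,\qquad \phi\in C_c^\infty .
\end{equation}

\subsection{Parallel coupling}
Consider two pairs $(u,u_*)$ and $(v,v_*)$, with differences $z_u,z_v$ and directions $n_u,n_v$ at angle $\omega$. Let $Q$ be a rotation of angle $\omega$ sending $n_v$ to $n_u$, about an axis orthogonal to both. Ambiguous cases are settled by any measurable choice. Draw $n_v'$ uniformly on the circle at angle $\theta$ from $n_v$, and put $n_u'=Qn_v'$. Each pair then undergoes a collision with deviation angle $\theta$.

\begin{Lem}[\cite{Rou13}]\label{lem:coupl}
The mean decrease of $|u-v|^2+|u_*-v_*|^2$ in this collision is
\[
\tfrac12\sin^2\theta\,\big(|z_u||z_v|-z_u\cdot z_v\big).
\]
If $n_v'$ is instead uniform on $\S^2$, the factor $\frac12\sin^2\theta$ becomes $\frac13$.
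\end{Lem}
\begin{proof}
The midpoints and the lengths $|z_u|,|z_v|$ are conserved. The decrease therefore equals $|z_u||z_v|(n_u'\cdot n_v'-\cos\omega)$. Since $\Tr Q=1+2\cos\omega$,
\[
\E[n_v'\cdot Qn_v']=\cos^2\theta\cos\omega+\tfrac12\sin^2\theta\,(\Tr Q-\cos\omega)=\cos\omega+\tfrac12\sin^2\theta\,(1-\cos\omega).
\]
The mean of $\sin^2\theta$ on $\S^2$ is $2/3$.
\end{proof}

\subsection{Two quoted estimates}\label{sec:quoted}
Let $D_0$ be the entropy production with $\gamma=0$. It is defined for densities of any mass.
\begin{enumerate}[(a)]
\item (Desvillettes \cite{Des}.) In the Landau case, if $f$ is normalized and has finite entropy and finite $D(f)$, then
\[
\int|\nabla\sqrt f|^2(1+|v|)^{-4}<\infty .
\]
We use this fact only qualitatively.
\item (Alexandre, Desvillettes, Villani and Wennberg \cite{ADVW}.) Let $\beta(\d\theta)=c\,\theta^{-1-\nu}\one_{\theta\le\theta_0}\d\theta$, and let $g\ge0$ have finite mass, energy and entropy. Then
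\begin{equation}\label{eq:ADVW}
\int|\widehat{\sqrt g}(\xi)|^2\,\mathfrak m(\xi)\,\d\xi\le C\big(D_0(g)+\|g\|_1^2\big),\qquad
\mathfrak m(\xi)=\int\big\langle\hat g(0)-|\hat g(\xi^-)|\big\rangle_\theta\,\beta(\d\theta).
\end{equation}
Here $\xi^-=(\xi-|\xi|\sigma)/2$, and $\langle\cdot\rangle_\theta$ is the mean over unit vectors $\sigma$ at angle $\theta$ from $\xi$. The constant depends only on $\beta$. This combines the cancellation lemma and the Fourier lower bound of \cite{ADVW}, and precedes any use of the entropy in that paper.
\end{enumerate}

\section{Energy at large velocities}\label{sec:tail}
\subsection{Collisions with a particle at rest}
If $v_*=0$, the outgoing speeds are $|v|\cos\frac\theta2$ and $|v|\sin\frac\theta2$. For $\phi(v)=|v|^2\chi(|v|)$ with $\chi$ vanishing at $0$, we thus have $L\Phi(v,0)=|v|^2\cA\chi(|v|)$, where
\begin{align*}
\cA\chi(r)&=\int\Big[\cos^2\tfrac\theta2\ \chi\big(r\cos\tfrac\theta2\big)+\sin^2\tfrac\theta2\ \chi\big(r\sin\tfrac\theta2\big)-\chi(r)\Big]\beta(\d\theta)&&\text{(Boltzmann)},\\
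\cA\chi(r)&=-\tfrac12r\chi'(r)-\chi(r)&&\text{(Landau)}.
\end{align*}
In both cases $\cA$ generates the process $re^{-S_s}$, where $S$ is a subordinator.

In the Boltzmann case $S$ has no drift. It jumps by $-\ln\cos\frac\theta2$ with intensity $\cos^2\frac\theta2\,\beta(\d\theta)$, and by $-\ln\sin\frac\theta2$ with intensity $\sin^2\frac\theta2\,\beta(\d\theta)$. We call $\Pi$ its L\'evy measure. It is non-zero and integrates $\min(x,1)$. In the Landau case, $S_s=s/2$ until an exponential time of mean one, and $S_s=\infty$ afterwards.

\begin{Lem}\label{lem:lin}
Assume $|(r\partial_r)^k\chi|\le K\min(1,r^5)$ for $0\le k\le3$. For $\rho\ge1$, set
\[
\phi(v)=|v|^2\chi(|v|/\rho),\qquad A(v)=|v|^{2+\gamma}(\cA\chi)(|v|/\rho).
\]
Then $|A(v)|\le CK\rho^\gamma|v|^2$. Moreover every solution or measure solution satisfies, for almost every $t$,
\[
\Big|\frac{\d}{\d t}\int\phi f_t-\int Af_t\Big|\le CK\Big(\rho^{\gamma-\kappa}+\one_{\gamma<-2}\,\rho^{-2}D(f_t)^{1/2}\Big).
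\]
\end{Lem}
\begin{proof}
By symmetry, consider pairs with $|v_*|\le|v|$, and put $m=\min(1,|v|/\rho)$. Then
\[
N_2\le CKm^5,\qquad N_3\le CK\rho^{-1}m^4,\qquad m\le|v|/\rho,\qquad |v|^\gamma m^4\le\rho^\gamma .
\]
The last inequality uses $|\gamma|<4$. Since $A(v)=|v|^\gamma L\Phi(v,0)$, Lemma~\ref{lem:sphere} gives
\begin{equation}\label{eq:A}
|A(v)|\le CK|v|^{2+\gamma}m^5\le CK\min\big(\rho^\gamma|v|^2,\ \rho^{\gamma-1}|v|^3\big).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\big|\one_{\cN^c}|z|^\gamma L\Phi(v,v_*)-A(v)-A(v_*)\big|\le CK\rho^{\gamma-\kappa}(1+|v|^2)(1+|v_*|^2).
\end{equation}
The term $A(v_*)$ obeys this bound by \eqref{eq:A}. For the other two terms there are three cases.
\begin{itemize}
\item Suppose $|v_*|\le|v|/2$ and the pair is not in $\cN$. When the second velocity runs over the segment $[0,v_*]$, the relative speed stays comparable to $|v|$. Lemma~\ref{lem:sphere} then gives
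\[
\big||z|^\gamma L\Phi(v,v_*)-A(v)\big|\le C|v_*||v|^\gamma(|v|N_2+|v|^2N_3)\le CK\rho^{\gamma-1}|v|^2|v_*| .
\]
\item Suppose $|v_*|\le|v|/2$ and the pair is in $\cN$. Then $|v|\le2$, and \eqref{eq:A} suffices.
\item Suppose $|v_*|>|v|/2$. Then $A(v)$ obeys the bound by \eqref{eq:A}. Outside $\cN$ we have $|z|^\gamma|L\Phi|\le CK|z|^{2+\gamma}m^5$. This is at most $CK\rho^{\gamma-1}|v|^3$ if $\gamma\ge-2$, and at most $CK\rho^{-4}|v|^4$ if $\gamma<-2$. Note that $-4\le\gamma-\kappa$.
\end{itemize}
This proves \eqref{eq:claim}. Integrating it against $F_t$ takes care of the first term of \eqref{eq:split}.

On $\cN$ we have $\|\nabla_S\Phi\|_\infty\le CK|z|^2\rho^{-2}|v|^2$ and $|v|^4\le C(1+|v|^2)(1+|v_*|^2)$. Hence
\[
\iint_\cN|z|^\gamma\|\nabla_S\Phi\|_\infty^2F_t\le CK^2\rho^{-4}.
\]
By \eqref{eq:CS}, the second term of \eqref{eq:split} is at most $CK\rho^{-2}D(f_t)^{1/2}$.
\end{proof}

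Take a smooth $\chi$ with $\one_{r\ge1}\le\chi\le\one_{r>1/2}$. For $s\le t$ and $\rho\ge1$, the lemma gives
\begin{equation}\label{eq:drift}
T(f_s,\rho)\le T(f_t,\rho/2)+C\rho^\gamma(t-s)+C\rho^{-2}(t-s)^{1/2}J(s,t)^{1/2}.
\end{equation}

\subsection{Dispersion of the arrival time}
\begin{Lem}\label{lem:disp}
There are constants $q>1$ and $r_0\ge1$, and a function $\chi(s,r)\ge0$ of $s,r\ge0$, with the following properties.
\begin{enumerate}[(i)]
\item $\partial_s\chi=r^\gamma\cA\chi$.
\item $|(r\partial_r)^k\chi|\le C(1+s)^3\min(1,r^5)$ for $k\le3$. The derivatives in $s$ satisfy bounds of the same form, locally uniformly in $s$.
\item $\chi\le C(1+s)^{-1/3}$.
\item The sum $\sum_{j\ge0}\chi(q^{j\gamma}s,q^{-j}r)$ is at most $C\min(1,r)$. It is at least $1/2$ when $s=0$ and $r\ge r_0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Fix a smooth $G\ge0$, supported in $[1/2,2]$, such that $\sum_{j\in\mathbb Z}G(2^{-j}x)=1$ for $x>0$. Then
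\begin{equation}\label{eq:part}
\one_{x\ge1}\le\sum_{j\ge0}G(2^{-j}x)\le\one_{x\ge1/2}.
\end{equation}

\emph{Case $\gamma=0$.} Take $q=2$ and $\chi(s,r)=\E\,G(re^{-S_s})$, which vanishes for $r\le1/2$. Properties (i), (ii) and (iv) are immediate. In the Landau case $\chi\le e^{-s}$. In the Boltzmann case, $|\E e^{\mathrm ixS_s}|\le e^{-csx^2}$ for $|x|\le c$. Esseen's inequality \cite{Ess} states that the probability of an interval of fixed length is at most $C\int_{-c}^c|\E e^{\mathrm ixS_s}|\,\d x$. Hence $\chi\le C(1+s)^{-1/2}$.

\emph{Case $\gamma<0$.} Put $b=-\gamma$ and $q=2^{1/b}$, and define
\[
I_\tau=\int_0^\tau e^{-bS_x}\d x,\qquad \zeta=I_\infty,\qquad \chi(s,r)=\E\,G(r^b\zeta-s).
\]
Thus $r^b\zeta$ is the time at which the process with generator $r^\gamma\cA$, started at $r$, reaches $0$. The variable $\zeta$ is positive, and the Markov property gives
\[
\E\zeta^k=\frac{k!}{\psi(b)\psi(2b)\cdots\psi(kb)}<\infty ,
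\]
where $\psi$ is the Laplace exponent of $S$; see \cite{BY}.

On the support of $G(r^b\zeta-s)$ we have $1/2\le r^b\zeta\le s+2$. Differentiation under the expectation and Markov's inequality give (ii). The sum in (iv) equals $\E\sum_jG(2^{-j}(r^b\zeta-s))$, so (iv) follows from \eqref{eq:part}. The Markov property also gives
\[
\chi(s,r)=\E\,\chi\big(s-r^bI_\tau,\ re^{-S_\tau}\big).
\]
Differentiating at $\tau=0$ yields $r^b\partial_s\chi=\cA\chi$, which is (i).

For (iii), we first show that every interval $I$ satisfies
\begin{equation}\label{eq:holder}
\P(\zeta\in I)\le C|I|^{1/2}.
\end{equation}
In the Landau case, $\P(\zeta>x)=(1-bx/2)_+^{2/b}$. This implies \eqref{eq:holder} because $b<4$.

In the Boltzmann case, choose $x_0>0$ so small that
\[
p_0:=\int_{x<x_0}(e^{bx}-1)\,\Pi(\d x)\ <\ p_1:=\Pi([x_0,\infty)).
\]
Write $S=S'+S''$, where $S''$ collects the jumps of size at least $x_0$. Let $\tau_1<\tau_2$ be the first two jump times of $S''$, and let $x_1$ be its first jump. Condition on $S'$, on $x_1$, on $\tau_2$, and on the path of $S''$ from time $\tau_2$ on. Then $\tau_1$ is uniform on $[0,\tau_2]$, and $\zeta$ is an increasing, absolutely continuous function of $\tau_1$ with derivative
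\[
(1-e^{-bx_1})e^{-bS'_{\tau_1}}\ge(1-e^{-bx_0})e^{-bS'_{\tau_2}} .
\]
The time $\tau_2$ is independent of $S'$ and has density $p_1^2\tau e^{-p_1\tau}$. It follows that
\[
\P(\zeta\in I)\le C|I|\ \E\big[e^{bS'_{\tau_2}}/\tau_2\big]=C|I|\,\frac{p_1^2}{p_1-p_0},
\]
which implies \eqref{eq:holder}.

Finally, \eqref{eq:holder} and Markov's inequality give
\[
\chi(s,r)\le\P\big(s+\tfrac12\le r^b\zeta\le s+2\big)\le C\min\Big(r^{-b/2},\frac{r^b}{1+s}\Big)\le C(1+s)^{-1/3}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{pro:tail}}
For $\rho\ge1$ and $\tau\ge0$, set
\[
\phi_{\rho,\tau}(v)=|v|^2\chi(\rho^\gamma\tau,|v|/\rho),\qquad \tau_\rho=\rho^{|\gamma|+\kappa/10}\le\rho^5 .
\]
By property (i), $\partial_\tau\phi_{\rho,\tau}$ is the function $A$ that Lemma~\ref{lem:lin} associates with $\phi_{\rho,\tau}$. By property (ii), that lemma applies with $K=C\rho^{3\kappa/10}$ as long as $\tau\le\tau_\rho$. We integrate the derivative of $\tau\mapsto\int\phi_{\rho,\tau}f_{t-\tau}$ and obtain, for $\tau\le\tau_\rho$,
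\begin{align}
\int\phi_{\rho,0}f_t-\int\phi_{\rho,\tau}f_{t-\tau}
&\le C\rho^{3\kappa/10}\Big(\tau_\rho\,\rho^{\gamma-\kappa}+\rho^{-2}\tau_\rho^{1/2}J(t-\tau,t)^{1/2}\Big)\notag\\
&\le C\rho^{-\kappa/10}\big(1+J(t-\tau,t)^{1/2}\big).\label{eq:shell}
\end{align}
The last line uses $2-|\gamma|/2\ge\kappa/2$. Moreover, property (iii) and the bound on the energy give
\begin{equation}\label{eq:past}
\int\phi_{\rho,\tau_\rho}f_{t-\tau_\rho}\le C\rho^{-\kappa/30}=C\rho^{-2\delta}.
\end{equation}

We may assume $R\ge r_0$. With $\rho_j=q^jR/r_0$, property (iv) gives
\[
T(f_t,R)\le2\sum_{j\ge0}\int\phi_{\rho_j,0}f_t .
\]
To prove the second statement of the proposition, use \eqref{eq:shell} with $\rho=\rho_j$ and $\tau=\tau_{\rho_j}$, then use \eqref{eq:past}, and sum over $j$.

To prove the first, do the same for the indices with $\tau_{\rho_j}\le t$. For the other indices take $\tau=t$ in \eqref{eq:shell}. The additional terms sum to at most
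\[
\sum_{j\ge0}\int\phi_{\rho_j,t}f_0\le C\int|v|^2\min(1,|v|/R)f_0 ,
\]
again by property (iv).\qed

\subsection{Proof of Theorems~\ref{the:A} and~\ref{the:B}}
We shall use a direct consequence of \eqref{eq:main}, obtained by choosing first $R$ and then $R'$:
\begin{equation}\label{eq:seq}
\text{if }\ \lim_{R\to\infty}\sup_kT(g_k,R)=0\ \text{ and }\ D(g_k)\to0,\quad\text{then }\ W(g_k)\to0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{the:A}]
By Proposition~\ref{pro:tail}(i) and dominated convergence, $\sup_tT(f_t,R)\to0$ as $R\to\infty$. For each $t$, choose $t'\in[t,t+1]$ with $D(f_{t'})\le\int_t^{t+1}D(f_\tau)\,\d\tau$. The right-hand side tends to zero, so $W(f_{t'})\to0$ by \eqref{eq:seq}. By \eqref{eq:cont}, $f_t$ also converges weakly to $M$. All these measures have the same energy, so $W(f_t)\to0$. This proves (i).

For (ii), choose $s\in[t/2,t]$ such that $h(f_t)\le h(f_s)$ and $D(f_s)=O(1/t)$. One radius $R$ satisfies $T(f_s,R)\le1/2$ at all times. For large $t$, Proposition~\ref{pro:ent} gives
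\[
h(f_t)\le C_RW(f_s)^a\longrightarrow0 .
\]
If $f_0$ has a moment of order $2+\eps$, then $\sup_tT(f_t,R)=O(R^{-\eps'})$ with $\eps'=\min(\eps,\delta)$. In \eqref{eq:main}, take $R'=R^{5/\eps'}$ and take for $R$ a small positive power of $t$. This bounds $W(f_s)$ by a negative power of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:B}(i)]
Proposition~\ref{pro:tail}(ii) gives $T(f_t,R)\le CR^{-\delta}$. The moment of order $p=2+\delta/2$ is therefore at most $C$, for all $t\le0$. We now follow the contraction argument of \cite{Rou13}.

Fix $t\le-1$. Let $g^\eps_s$, for $0\le s\le1$, solve the equation with kernel $\beta_\eps=\one_{\theta>\eps}\beta$ and initial datum $f_t$. Denote by $\bar\beta$ the mass of $\beta_\eps$. The equation reads
\[
\partial_sg^\eps_s=\bar\beta\,\big(Q^+g^\eps_s-g^\eps_s\big),
\]
where $Q^+g$ is the law of a velocity after one collision. Lemma~\ref{lem:sphere} with $\phi=|v|^p$ shows that the $p$-th moment $m_p$ of $g^\eps_s$ satisfies $m_p'\le Cm_p$. Hence $T(g^\eps_s,R)\le CR^{-\delta/2}$, uniformly in $\eps$ and $s\le1$.

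Apply Lemma~\ref{lem:align} below with $R=CW^{-4/\delta}$. It shows that an optimal coupling of $M$ and $g^\eps_s$ satisfies $\cC\ge c\,W(g^\eps_s)^k$, where $k=2+8/\delta$. For small $\eps$, Lemma~\ref{lem:coupl} then gives
\[
W(Q^+g^\eps_s)^2\le W(g^\eps_s)^2-c\,\bar\beta^{-1}W(g^\eps_s)^k .
\]
By Duhamel's formula and the convexity of $W^2$, the function $s\mapsto W(g^\eps_s)$ is non-increasing, and
\[
W(g_1^\eps)^2\le W(f_t)^2-c\,W(g_1^\eps)^k .
\]

We let $\eps\to0$ as in \cite{TV99}. The Fourier transform of $Q^+g$ is an average of products $\hat g(\xi^+)\hat g(\xi^-)$ with $|\xi^+|^2+|\xi^-|^2=|\xi|^2$. So $Q^+$ does not increase the distance $\sup_\xi|\hat g_1-\hat g_2|/|\xi|^2$. By Lemma~\ref{lem:sphere}, $f$ solves the truncated equation up to an error whose Fourier transform is at most $C|\xi|^2\int_{\theta\le\eps}\theta^2\beta(\d\theta)$. Hence $g_1^\eps\to f_{t+1}$ weakly. The energies are equal, so the convergence also holds in $W_2$.

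We have shown that $W(f_{t+1})^2\le W(f_t)^2-c\,W(f_{t+1})^k$. By iteration, for all $t\le0$ and all integers $N\ge1$,
\[
2\ge W(f_{t-N})^2\ge cN\,W(f_t)^k .
\]
Therefore $W(f_t)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:B}(ii)]
Write $h_t=h(f_t)$ and $D_t=D(f_t)$. Let $R_t$ be the least $R\ge3$ such that $T(f_t,R)\le1/4$.

\emph{Step 1.} We show that, for $s\le t\le0$,
\begin{equation}\label{eq:step1}
h_s\le C\ln(R_t+t-s)+C\ln(2+D_s).
\end{equation}
If $\gamma\ge-2$, Proposition~\ref{pro:tail}(ii) gives $R_s\le C$, and \eqref{eq:ent} applies directly. If $\gamma<-2$, then $J(s,t)\le h_s$ by \eqref{eq:H}. So \eqref{eq:drift} gives $T(f_s,\rho)\le1/2$ for
\[
\rho=2R_t+C(1+t-s+h_s).
\]
Apply \eqref{eq:ent} with this radius, and absorb the term $C\ln(1+h_s)$ into the left-hand side.

\emph{Step 2.} We remove $D_s$ from \eqref{eq:step1}. Fix $s\le t$, and put
\[
\Lambda=\ln(R_t+t-s+1),\qquad s_j=s-1+2^{-j},\qquad y_j=h_{s_j}.
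\]
The sequence $(y_j)$ is bounded by $h_{s-1}<\infty$. By \eqref{eq:H}, the interval $[s_{j+1},s_j]$ contains a time at which $D\le2^{j+1}y_{j+1}$. We apply \eqref{eq:step1} at that time and use the monotonicity of $h$:
\[
y_j\le C(\Lambda+j)+C\ln(2+y_{j+1})\le C(\Lambda+j)+\tfrac12y_{j+1}.
\]
Iteration gives $y_0\le C\Lambda$, that is,
\begin{equation}\label{eq:step2}
h_s\le C\ln(R_t+t-s+1),\qquad s\le t\le0 .
\end{equation}

\emph{Step 3.} By \eqref{eq:H} and \eqref{eq:step2}, $J(t-\rho^5,t)\le C\ln(R_t+\rho)$. Proposition~\ref{pro:tail}(ii) then gives
\[
T(f_t,R)\le CR^{-\delta}\ln R_t .
\]
If $R_t>6$, the choice $R=R_t/2$ yields $1/4\le CR_t^{-\delta}\ln R_t$. Hence $R_t\le C$ for all $t\le0$. It follows that $T(f_t,R)\le CR^{-\delta}$ and, by \eqref{eq:step2} with $s=t$, that $h_t\le C$.

\emph{Step 4.} Now $\int_{-\infty}^0D_t\,\d t<\infty$, so $D_{t_k}\to0$ along some sequence $t_k\to-\infty$. Then $W(f_{t_k})\to0$ by \eqref{eq:seq}, and $h_{t_k}\to0$ by Proposition~\ref{pro:ent}. Since $h$ is non-negative and non-increasing, it vanishes identically.
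\end{proof}

\section{Distance / entropy production inequalities}\label{sec:ineq}
\subsection{The parallelogram inequality}
\begin{Lem}[after \cite{Rou13}]\label{lem:par}
Let $X,U$ be random vectors with $\E(1+|X|^2)(1+|U|^2)<\infty$, and let $(X_*,U_*)$ be an independent copy of $(X,U)$. Then \eqref{eq:par} holds. If $X$ and $U$ are centered, then moreover
\begin{equation}\label{eq:par2}
\tfrac12\,\E\big|(X-X_*)\times(U-U_*)\big|^2\ge\E|X\times U_*|^2+\big|\E[X\otimes U]\big|^2-\big(\E[X\cdot U]\big)^2,
\end{equation}
where the matrix norm is the Euclidean one.
\end{Lem}
\begin{proof}
Assume that $X$ and $U$ are centered, and write
\[
(X-X_*)\times(U-U_*)=(X\times U+X_*\times U_*)-(X\times U_*+X_*\times U).
\]
The two brackets are orthogonal in $L^2$, because each cross term is linear in one of the two centered copies. Discard the first bracket. Expanding the second with
\[
(X\times U_*)\cdot(X_*\times U)=(X\cdot X_*)(U\cdot U_*)-(X\cdot U)(X_*\cdot U_*)
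\]
gives \eqref{eq:par2}.

Both sides of \eqref{eq:par} are unchanged when $X$ is translated or when $\lambda X+a$ is added to $U$. We may therefore assume that both vectors are centered and that $\E[X\cdot U]=0$. Let $\Sigma$ be the covariance matrix of $X$. Then
\begin{equation}\label{eq:cov}
\E|X\times U_*|^2=\E\big[U\cdot(\Tr\Sigma\ \mathrm{Id}-\Sigma)U\big].
\end{equation}
The least eigenvalue of $\Tr\Sigma\ \mathrm{Id}-\Sigma$ is $\min_\ell\E\,\dist(X,\ell)^2$, so \eqref{eq:par2} implies \eqref{eq:par}.
\end{proof}

Since the lemma holds for arbitrary laws, we may apply it after truncation.

\begin{Lem}\label{lem:align}
Let $f$ be a normalized probability measure, and let $(u,v)$ be an optimal coupling of $M$ and $f$. With $\cC$ as in \eqref{eq:C}, we have for $R\ge2$
\[
W(f)^2\le C\big(R^2\cC+T(f,R)+R^{-1}\big).
\]
\end{Lem}
\begin{proof}
Since $W(f)^2\le2$, we may assume $R^2\cC\le1$. The event $B=\{|u|\le R,\ |v|\le R\}$ satisfies $\P(B^c)\le2R^{-2}\le1/2$. As $u$ is Gaussian, any event of probability at least $1/2$ satisfies
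\begin{equation}\label{eq:gauss}
\min_\ell\E[\one_B\,\dist(u,\ell)^2]\ge c,\qquad \E[\one_B|\lambda u+a|^2]\ge c(\lambda^2+|a|^2).
\end{equation}
When both copies lie in $B$,
\[
|z_u\times z_v|^2\le8R^2\big(|z_u||z_v|-z_u\cdot z_v\big).
\]
Inequality \eqref{eq:par}, applied to the law of $(u,v)$ conditioned on $B$, thus provides $\lambda$ and $a$ with
\[
\E[\one_B|v-\lambda u-a|^2]\le CR^2\cC .
\]
By \eqref{eq:gauss}, $|\lambda|+|a|\le C$. On the complement of $B$,
\[
\E[\one_{B^c}(1+|u|^2)]\le C/R,\qquad \E[\one_{B^c}|v|^2]\le T(f,R)+R^2\,\P(|u|>R)\le T(f,R)+C/R .
\]
Therefore $\E|v-\lambda u-a|^2\le C(R^2\cC+T(f,R)+R^{-1})$.

Finally, $0\le\E[u\cdot v]\le1$ by optimality. The normalization then gives
\[
\E|v-\lambda u-a|^2\ge1-(\E[u\cdot v])^2\ge1-\E[u\cdot v]=\tfrac12W(f)^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{pro:dist}}
Write $W=W(f)$. Start from two independent copies of an optimal coupling, and perform one parallel-coupled collision with a uniform outgoing direction. Afterwards $(u,u_*)$ still has law $M\otimes M$, and $(v,v_*)$ has density $\overline F$. By Lemma~\ref{lem:coupl},
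\[
W_2(\overline F,M\otimes M)^2\le2W^2-\tfrac13\cC .
\]
On the other hand, $W_2(F,M\otimes M)=\sqrt2\,W$. With $\eta=W_2(F,\overline F)$, the triangle inequality gives
\[
\sqrt2\,W\le\eta+\big(2W^2-\cC/3\big)^{1/2},\qquad\text{hence}\qquad \cC\le6\sqrt2\,W\eta .
\]
Lemma~\ref{lem:align} and Young's inequality now yield
\begin{equation}\label{eq:eta}
W^2\le C\big(R^4\eta^2+T(f,R)+R^{-1}\big).
\end{equation}

The densities $F$ and $\overline F$ give the same mass to each collision sphere, and such a sphere has squared diameter $2|z|^2$ in $\R^6$. Moving the excess $(F-\overline F)_+$ within each sphere shows that
\[
\eta^2\le\iint|z|^2|F-\overline F| .
\]
The region $|z|>2R'$ contributes at most $C\,T(f,R')$, since there one of the two speeds exceeds $R'$. On the region $|z|\le2R'$ we have $|z|^\gamma\ge(2R')^{-4}$. By the Cauchy--Schwarz inequality and \eqref{eq:poin}, this region contributes at most
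\[
CR'^2\Big(\iint_{|z|\le2R'}\cE(F,\ln F)\Big)^{1/2}\le CR'^4D(f)^{1/2}.
\]
Inserting these two bounds into \eqref{eq:eta} proves \eqref{eq:main}.\qed

\subsection{Proof of Proposition~\ref{pro:ent}}
We may assume that $D=D(f)$ is finite. Let $B_R$ be the centered ball of radius $R$. On it, $f$ has mass at least $8/9$, energy at least $1/2$, and momentum of norm at most $1/3$. Hence
\begin{equation}\label{eq:spread}
\iint_{B_R\times B_R}|z|^2F\ge\frac23,\qquad \iint_{B_R\times B_R}\one_{|z|\ge1/2}\,F\ge\frac1{10R^2}.
\end{equation}
The second bound follows from the first, because $|z|\le2R$.

For $\rho\ge R$, set $g=f\,e^{-|v|^2/\rho^2}$. Its mass lies in $[c,1]$, and $g\ge f/e$ on $B_R$. The weight $e^{-(|v|^2+|v_*|^2)/\rho^2}$ is constant on collision spheres, and it is at most $C\rho^4|z|^\gamma$. Therefore
\[
D_0(g)\le C\rho^4D .
\]
We claim that, for some $s\in(0,1]$ depending only on the kernel,
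\begin{equation}\label{eq:sob}
\|\sqrt g\|_{H^s}\le C\rho^4(1+D).
\end{equation}

\emph{Landau case.} Let $V$ have density $g/\|g\|_1$, and put $X=V-\E V$ and $U=\nabla\ln g(V)$. By fact (a) of Section~\ref{sec:quoted} and the Gaussian weight, Lemma~\ref{lem:par} applies. Integration by parts gives $\E U=0$ and $\E[X\otimes U]=-\mathrm{Id}$. Moreover,
\[
D_0(g)=\tfrac18\|g\|_1^2\ \E\big|(X-X_*)\times(U-U_*)\big|^2 .
\]
Let $T_1\ge T_2\ge T_3$ be the eigenvalues of the covariance of $X$, and let $I_k=\E U_k^2$ in a corresponding eigenbasis. By \eqref{eq:par2} and \eqref{eq:cov},
\[
(T_2+T_3)I_1+(T_1+T_3)I_2+(T_1+T_2)I_3\le C(1+D_0(g)).
\]
By \eqref{eq:spread}, $T_1\ge c$, so $I_2+I_3\le C(1+D_0(g))$. The Cauchy--Schwarz inequality gives $T_2I_2\ge1$. Hence $I_1\le C(1+D_0(g))I_2\le C(1+D_0(g))^2$. This proves \eqref{eq:sob} with $s=1$.

\emph{Boltzmann case.} The entropy production increases with $\beta$, so we may replace $\beta$ by the kernel of \eqref{eq:ADVW}. Since $\hat g(0)\le1$,
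\[
\hat g(0)-|\hat g(\xi^-)|\ge\frac12\big(\hat g(0)^2-|\hat g(\xi^-)|^2\big)=\frac12\iint\big(1-\cos(\xi^-\cdot z)\big)g(v)g(v_*).
\]
Let $\omega$ be the angle between $\xi$ and $z$, and let $\varphi$ be the azimuth of $\sigma$. Then
\[
\xi^-\cdot z=\tfrac12|\xi||z|\big((1-\cos\theta)\cos\omega-\sin\theta\sin\omega\cos\varphi\big).
\]
Put $\Theta(\theta)=|\xi||z|(\theta^2+\theta\sin\omega)$. The last formula gives
\[
|\xi^-\cdot z|\le\Theta(\theta),\qquad \big\langle(\xi^-\cdot z)^2\big\rangle_\theta\ge c\,\Theta(\theta)^2 .
\]
Suppose $|z|\ge1/2$ and $|\xi|\ge2\theta_0^{-2}$, and define $\theta_1$ by $\Theta(\theta_1)=1$. Then $\theta_1\le(|\xi||z|)^{-1/2}\le\theta_0$. For $\theta\in[\theta_1/2,\theta_1]$ we have $\langle1-\cos(\xi^-\cdot z)\rangle_\theta\ge c$, and this interval has $\beta$-measure $c\,\theta_1^{-\nu}\ge c|\xi|^{\nu/2}$. By \eqref{eq:spread},
\[
\mathfrak m(\xi)\ge cR^{-2}|\xi|^{\nu/2}\qquad\text{for }|\xi|\ge2\theta_0^{-2}.
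\]
Inequality \eqref{eq:ADVW} now gives \eqref{eq:sob} with $s=\nu/4$.

\emph{The entropy bound.} Let $p=3/(3-2s)>1$. By \eqref{eq:sob} and Sobolev's inequality,
\[
\|f\|_{L^p(B_\rho)}\le C\rho^8(1+D)^2\qquad\text{for all }\rho\ge R .
\]
Let $\Omega_0=B_R$ and $\Omega_j=B_{2^jR}\setminus B_{2^{j-1}R}$ for $j\ge1$. The mass $m_j$ of $f$ on $\Omega_j$ is at most $4^{1-j}$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\int_{\Omega_j}f\ln f\le\frac{m_j}{p-1}\ln\frac{\int_{\Omega_j}f^p}{m_j}\le C\,4^{-j}\big(j+\ln(R(2+D))\big).
\end{equation}
Since $h(f)=\int f\ln f-\int M\ln M$, summing over $j$ proves \eqref{eq:ent}.

\emph{Interpolation.} Assume now $D\le1$, and take $\rho=2^jR$. By \eqref{eq:sob}, $\|g(\cdot+x)-g\|_1\le C\rho^4|x|^s$. Mollify $(f-M)e^{-|v|^2/\rho^2}$ at a scale $\eps\le1$. By Kantorovich duality, the mollified function has $L^1$ norm at most $CW(f)/\eps$. The choice $\eps=(W(f)/2)^{1/2}$ gives
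\[
\|f-M\|_{L^1(B_\rho)}\le C\big(\rho^4\eps^s+W(f)/\eps\big)\le C\rho^4W(f)^{s/2}.
\]
We use the elementary inequality
\[
|x\ln x-y\ln y|\le C|x-y|^{1/2}+C|x-y|(x+y)^{(p-1)/2},\qquad x,y\ge0 .
\]
With the Cauchy--Schwarz inequality and the $L^p$ bound, it shows that
\[
\int_{B_\rho}|f\ln f-M\ln M|\le C\rho^{C}W(f)^{s/4}.
\]
Outside $B_\rho$, \eqref{eq:jensen} gives $\int(f\ln f-M\ln M)\le C_R/\rho$. Altogether,
\[
h(f)\le C_R\big(\rho^CW(f)^{s/4}+\rho^{-1}\big).
\]
Optimizing over $j\ge0$ yields $h(f)\le C_RW(f)^a$ for some $a>0$.\qed

\end{document}
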